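\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\rank}{\mathrm{rank}_{\mathbb{R}}}

\begin{document}

\title{Tangent cones and nonsmooth actions of higher rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M^{r}$ be a closed manifold and $\Gamma$ a subgroup of finite index in $\SL_n(\Z)$, where $n\geq 3$ and $r<n-1$. We prove that an action of $\Gamma$ on $M$ by bi-Lipschitz homeomorphisms has finite image if these are piecewise $C^1$, or definable in an o-minimal structure, or differences of convex maps. The same holds for lattices in simple linear Lie groups of higher rank exceeding $r$. This proves Zimmer's conjecture for $\SL_n(\Z)$, with the sharp bound and on all closed manifolds, for a class of homeomorphisms containing the smooth and the piecewise linear ones. For arbitrary volume-preserving bi-Lipschitz actions with $r<n$, we show that almost every orbit is finite.
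\end{abstract}

\section{Introduction}

Let $\Gamma$ be a subgroup of finite index in $\SL_n(\Z)$. It acts with infinite image on the sphere $S^{n-1}$ of rays in $\R^n$. The topological form of Zimmer's conjecture predicts that no compact manifold of smaller dimension carries such an action.

\begin{conjecture}\label{conj}
For $n\geq 3$ and $r<n-1$, every homomorphism from $\Gamma$ to the homeomorphism group of a compact $r$-manifold has finite image.
\end{conjecture}

The case $r=1$ is due to Witte \cite{wi}, and Deroin and Hurtado \cite{dh} extend it to other lattices. For the full group $\SL_n(\Z)$, Weinberger \cite{we} treats tori, Bridson and Vogtmann \cite{bv} treat spheres, and Ye \cite{ye} treats connected orientable manifolds whose Euler characteristic is not divisible by $6$. These three results depend on torsion. On an arbitrary manifold, Brown, Fisher and Hurtado \cite{bfh1,bfh2,bfh3} prove the conjecture for $C^{1+\beta}$ diffeomorphisms, and with the work of Brown, Damjanovi\'c and Zhang \cite{bdz} it is known for $C^1$ diffeomorphisms. The closest earlier result for nondifferentiable maps is that of Ye \cite{yepl}. It covers piecewise linear actions on surfaces other than the torus and the Klein bottle, for $n\geq5$.

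In this article a manifold has no boundary and comes with a fixed atlas. A homeomorphism is said to have a regularity property if it has that property locally in the charts. A continuous map $f$ is \emph{piecewise $C^1$} if near each point there are finitely many $C^1$ maps $f_1,\dots,f_m$ with $f(y)\in\{f_1(y),\dots,f_m(y)\}$ for all $y$. Nothing is assumed about the shape of the pieces. Throughout, $G$ denotes a connected simple linear Lie group of real rank at least two.

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in $G$ and $M^r$ a closed manifold with $r<\rank G$. Suppose that $\Gamma$ acts on $M$ by bi-Lipschitz homeomorphisms of one of the following kinds:
\begin{enumerate}
\item[(a)] piecewise $C^1$ maps;
\item[(b)] maps definable in an o-minimal expansion of the real field, for example semialgebraic or subanalytic maps;
\item[(c)] maps whose components are differences of convex functions.
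\end{enumerate}
Then the action has finite image. More generally, this holds for every conical action.
\end{theorem}

Conical actions are defined in Section 2. Roughly, the differential is allowed to be discontinuous, but it must have a blow-up limit at every point. Taking $G=\SL_n(\R)$ gives Conjecture \ref{conj} for these actions.

Parts of the proof need less regularity. Let $n(G)$ be the least dimension of a nontrivial real representation of the Lie algebra $\mathfrak g$. Let $d(G)$ be the least dimension of a nontrivial homogeneous space of a compact form of a simple factor of $\mathfrak g_{\mathbb C}$.

\begin{theorem}\label{lip}
Let a lattice $\Gamma$ in $G$ act by bi-Lipschitz homeomorphisms on a closed connected manifold $M^r$.
\begin{enumerate}
\item[(i)] Suppose that $r<\rank G$ and that every element has one-sided directional derivatives at every point. Then every nonempty closed invariant set contains a finite orbit.
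\item[(ii)] Suppose that $r<\min\{n(G),d(G)\}$ and that $\Gamma$ preserves an absolutely continuous probability measure. Then almost every orbit, for this measure, is finite. If the action is conical, it has finite image.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) For $\SL_n(\Z)$ the bounds are $r<n-1$ in Theorem \ref{main} and $r<n$ in Theorem \ref{lip}(ii). They are sharp, by the actions on $S^{n-1}$ and $T^n$. For other groups $G$, the bound in Theorem \ref{main} is that of the $C^1$ theory, and the bound in Theorem \ref{lip}(ii) is the conjectured one \cite{bfh3}.

(ii) Class (a) contains the $C^1$, piecewise linear and piecewise projective homeomorphisms. The singular sets of different generators may be tangent to infinite order.

(iii) In cases (a) and (b), manifolds with boundary are covered by doubling.
\end{remark}

The method of \cite{bfh1} bounds the growth of derivatives, using the continuity of the derivative cocycle. We make no uniform estimate of this kind. Instead we find an invariant measure, show that it is carried by finite orbits, and study the tangent cone at a periodic point.

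Several ideas are borrowed. The first step uses the suspension and its Lyapunov functionals as in \cite{brw,bfh1}, and an element in their common kernel, an idea of Hurtado used in \cite{bdz}. It is a nonsmooth form of the invariance principle of Ledrappier \cite{le} and Avila--Viana \cite{av}. Differentiation along a subspace attached to a singular measure is in the spirit of Alberti--Marchese \cite{am}. The second step extends Zimmer's theorem on discrete spectrum (\cite{zi91}, see also \cite{fs}), and combines it with the classical doubling argument against small subgroups \cite{mz}. The last step adapts Thurston's stability theorem \cite{th}.

We do not settle Conjecture \ref{conj} for arbitrary homeomorphisms, or even for arbitrary bi-Lipschitz ones. Our proof needs tangent maps at points which may form a Lebesgue null set, where Rademacher's theorem gives no information.

\section{Proofs}

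Let $f$ be a locally bi-Lipschitz homeomorphism between open subsets of $\R^r$. For $t>0$ put
\[
f_{x,t}(v)=\frac{f(x+tv)-f(x)}{t}.
\]
If these maps converge pointwise as $t\to0$, they converge locally uniformly, and the limit $T_xf$ is the \emph{tangent map}. It is a positively homogeneous bi-Lipschitz homeomorphism of $\R^r$, so it induces a bi-Lipschitz homeomorphism of the sphere $S^{r-1}$ of rays. Tangent maps satisfy the chain rule, and the inverse of $f$ has tangent map $(T_xf)^{-1}$ at $f(x)$.

By induction on $r$, we call $f$ \emph{conical} if the following hold at every point $x$.
\begin{enumerate}
\item[(C1)] The differentials $Df_{x,t}$ converge in $L^1_{\mathrm{loc}}(\R^r)$ as $t\to0$.
\item[(C2)] If $r\geq2$, the homeomorphism of $S^{r-1}$ induced by $T_xf$ is conical in stereographic charts.
\end{enumerate}
The maps $f_{x,t}$ are uniformly Lipschitz and vanish at $0$. Hence (C1) implies that $T_xf$ exists and that $Df_{x,t}\to D(T_xf)$. An action is conical if each element is conical in the charts.

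\begin{lemma}\label{examples}
Bi-Lipschitz maps of the kinds (a), (b) and (c) are conical.
\end{lemma}

\begin{proof}
In each case we check (C1), and show that the induced map of the sphere is of the same kind. The lemma then follows by induction on $r$. Since $Df$ is locally bounded, almost everywhere convergence suffices for (C1).

(a) We may assume $f_i(x)=f(x)$ for all $i$. Put $A_i=Df_i(x)$. Let $B$ be a closed ball missing all the subspaces $\ker(A_i-A_j)$ with $A_i\neq A_j$. For small $t_0$, we have $f_i\neq f_j$ on the connected set $W=\{x+tv:0<t<t_0,\ v\in B\}$ whenever $A_i\neq A_j$. The relatively closed sets $\{f=f_i\}$ cover $W$, so those which meet $W$ all have the same $A_i$. As $Df=Df_i$ almost everywhere on $\{f=f_i\}$, we get $Df_{x,t}\to A_i$ on $B$. This proves (C1), and shows that $T_xf(v)\in\{A_1v,\dots,A_mv\}$ for all $v$. The map of the sphere is therefore piecewise $C^1$.

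(b) The points where $f$ is not differentiable form a definable null set. By Fubini's theorem and o-minimality, for almost every $v$ the point $x+tv$ avoids this set for all small $t$. The bounded definable function $t\mapsto Df(x+tv)$ has a limit, by the monotonicity theorem \cite{vdd}. The tangent map is definable, and so is the map of the sphere.

(c) The rescalings of a convex function converge to a convex function, and their gradients converge almost everywhere. So (C1) holds and $T_xf$ is of kind (c). This class contains the smooth maps and is closed under composition \cite{ha}.
\end{proof}

We use the following known facts. Here $S$ is a finite symmetric generating set of $\Gamma$ and $|\gamma|$ is the word length. Finite-index subgroups of $\Gamma$ are again lattices.

\begin{lemma}\label{facts}
Let $\Gamma$ be a lattice in $G$.
\begin{enumerate}
\item[(i)] \emph{(Kazhdan; see \cite{bhv}.)} There is $C$ such that, in every unitary representation $\mathcal H$, we have $\mathrm{dist}(\xi,\mathcal H^\Gamma)\leq C\max_{s\in S}\|s\xi-\xi\|$. Also $\mathrm{Hom}(\Gamma,\R)=0$.
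\item[(ii)] \emph{(\cite{lmr}, \cite{sh}.)} There is a Borel fundamental domain $\mathcal F$ for $G/\Gamma$ with the following property. Define $\beta(h,g)\in\Gamma$ by $hg\in\mathcal F\beta(h,g)$. For compact $Q\subset G$, the function $\sup_{h\in Q}|\beta(h,\cdot)|$ lies in $L^p(\mathcal F)$ for all $p<\infty$.
\item[(iii)] \emph{(Zimmer \cite{zi}; Fisher--Margulis \cite{fm}, Theorem 1.4.)} Consider a measurable linear cocycle of dimension less than $n(G)$ over an ergodic probability-preserving action of $\Gamma$. If it is bounded for each $\gamma$, it preserves a measurable inner product.
\item[(iv)] \emph{(Margulis \cite{ma}; see \cite{bfh1}, Section 7.)} If $\Gamma$ has dense image in a compact Lie group $K$, every homogeneous space of $K$ is finite or has dimension at least $d(G)$.
\end{enumerate}
\end{lemma}

Both $n(G)$ and $d(G)$ exceed $\rank G$. Indeed, the restricted weights of a nontrivial representation span a space of dimension $\rank G$ and have sum zero. For $d(G)$, note that a torus acting almost effectively on a closed connected manifold has smaller dimension than the manifold, unless the manifold is a torus. A homogeneous space of a compact simple group is never a torus of positive dimension.

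Now let a finitely generated group $\Gamma$ act by bi-Lipschitz homeomorphisms on a closed manifold $M^r$. Partition $M$ into finitely many Borel sets, each relatively compact in a chart, and translate their images far apart. This identifies $M$ with a bounded Borel subset of $\R^r$. The tangent map $T_x\gamma$ is computed in the charts attached to $x$ and $\gamma x$. Let $M'$ be the set of $x$ at which $T_x\gamma$ exists for all $\gamma$. It is Borel and invariant. Treating the generators first and iterating, we find $L>1$ with two properties:
\begin{itemize}
\item $T_x\gamma$ is $L^{|\gamma|}$-Lipschitz for $x\in M'$;
\item the image under $\gamma$ of the part of $M$ in a small dyadic cube meets at most $L^{|\gamma|}$ dyadic cubes of the same size.
\end{itemize}

The tangent maps are not linear. For $x\in M'$, define
\[
V_x=\{v\in\R^r: T_x\gamma(w+tv)=T_x\gamma(w)+t\,T_x\gamma(v)\text{ for all }\gamma\in\Gamma,\ w\in\R^r,\ t\in\R\}.
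\]
This is a linear subspace depending measurably on $x$, and each $T_x\gamma$ is linear on it. The identity $T_{\gamma x}\gamma'=T_x(\gamma'\gamma)\circ(T_x\gamma)^{-1}$ shows that $T_x\gamma(V_x)=V_{\gamma x}$. We thus obtain a linear cocycle
\[
D_x\gamma=T_x\gamma|_{V_x}:V_x\longrightarrow V_{\gamma x}.
\]
Let $P_x$ be the orthogonal projection onto $V_x$. The next lemma says that, along any measure, the action is differentiable with derivative $D$.

\begin{lemma}\label{diff}
Let $\mu$ be a probability measure on $M'$ and $\eta>0$. There is a compact set $E\subset M'$ with $\mu(E)>1-\eta$ such that, for each $\gamma$,
\begin{align*}
y-x&=P_x(y-x)+o(|y-x|),\\
\gamma y-\gamma x&=D_x\gamma\,P_x(y-x)+o(|y-x|),
\end{align*}
uniformly for $x,y\in E$ as $|y-x|\to0$. We may also require countably many given measurable functions to be continuous on $E$.
\end{lemma}

\begin{proof}
Use the theorems of Lusin and Egorov to choose $E$ as follows. The given functions, and $P_x$, $\gamma x$ and $T_x\gamma$ for each $\gamma$, are continuous in $x\in E$. Moreover, the rescalings of each $\gamma$ at $x$ converge to $T_x\gamma$ on bounded sets, uniformly in $x\in E$.

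Take distinct $x_i,y_i\in E$ tending to $x$. Put $\delta_i=|y_i-x_i|$ and assume $(y_i-x_i)/\delta_i\to v$. For large $i$, the element $\gamma$ is represented at $x_i$ and at $y_i$ by the same map $f$. For $w\in\R^r$,
\[
\frac{f(y_i+\delta_iw)-f(x_i)}{\delta_i}=\frac{f(y_i+\delta_iw)-f(y_i)}{\delta_i}+\frac{f(y_i)-f(x_i)}{\delta_i}.
\]
In the limit, $T_x\gamma(w+v)=T_x\gamma(w)+T_x\gamma(v)$. Replacing $w$ by $w-v$ and using positive homogeneity gives $v\in V_x$. Also $(\gamma y_i-\gamma x_i)/\delta_i\to D_x\gamma(v)$. Both estimates follow by compactness.
\end{proof}

We first construct an invariant measure. Below, $H(\cdot\mid\cdot)$ and $I(\cdot\,;\cdot\mid\cdot)$ denote conditional entropy and conditional mutual information.

\begin{theorem}\label{measure}
Let $\Gamma$ be a lattice in $G$. Suppose that $M'=M$ and $r<\rank G$. Then every nonempty closed invariant set $X\subset M$ carries an invariant probability measure.
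\end{theorem}

\begin{proof}
The group $G$ acts on the suspension $(G\times X)/\Gamma$, which we identify with $\mathcal F\times X$. Let $A=\exp\mathfrak a$ be a maximal split Cartan subgroup. The probability measures on the suspension which project to the Haar probability measure of $G/\Gamma$ form a compact convex set. So some of them are $A$-invariant. Choose an extreme one, $m$. It is $A$-ergodic, because the Haar measure is. Its disintegration is a measurable family $(\nu_g)_{g\in G}$ of probability measures on $X$, with
\[
\nu_{g\gamma}=\gamma^{-1}\nu_g,\qquad \nu_{ag}=\nu_g\quad(\gamma\in\Gamma,\ a\in A)
\]
almost everywhere. It suffices to prove that $\nu$ is essentially constant.

By Lemma \ref{facts}(ii), the higher rank Oseledets theorem \cite{brw2} applies to the cocycle $D_x\beta(a,g)$ over $m$. It gives at most $r$ linear functionals on $\mathfrak a$ whose values at $Y$ are the Lyapunov exponents of $\exp Y$. Since $r<\dim\mathfrak a$, they vanish at a common $Z\neq0$. Let $\alpha$ be a restricted root with $\alpha(Z)\neq0$, and let $u_t=\exp(tW)$ with $W\in\mathfrak g_\alpha$. The root spaces of this kind generate a nonzero ideal, hence all of $\mathfrak g$. So we need only show that $\nu_{u_tg}=\nu_g$.

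Choose $a\in\exp(\R Z)$ with $au_ta^{-1}=u_{2t}$. By the choice of $Z$ and Kingman's theorem,
\begin{equation}\label{zero}
\int\log^+\|D_x\beta(a^q,g)\|\,dm(g,x)=o(q).
\end{equation}

Pick $g\in\mathcal F$ and $t\in[0,1)$ independently and uniformly, and then pick $x$ with law $\nu_{u_tg}$. Let $\varepsilon_1,\varepsilon_2,\dots$ be the binary digits of $t$, and write $\varepsilon^q=(\varepsilon_1,\dots,\varepsilon_q)$. Define $t_q\in[0,1)$, $g_q\in\mathcal F$, $\gamma_q\in\Gamma$ and $x_q\in X$ by
\[
t=\tau_q+2^{-q}t_q,\quad \tau_q=\sum_{i\leq q}2^{-i}\varepsilon_i,\qquad a^qu_{\tau_q}g=g_q\gamma_q,\qquad x_q=\gamma_qx.
\]
Then $u_{t_q}g_q=a^qu_tg\gamma_q^{-1}$, so $\nu_{u_{t_q}g_q}=\gamma_q\nu_{u_tg}$. For fixed $\varepsilon^q$, the map $g\mapsto g_q$ is a measure-preserving bijection of $\mathcal F$. Therefore, conditionally on $\varepsilon^q$, the triple $(g_q,t_q,x_q)$ has the same law as $(g,t,x)$. The first digit of $t_q$ is $\varepsilon_{q+1}$, so the chain rule gives
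\begin{equation}\label{linear}
I(\varepsilon^q;x\mid g)=q\,I(\varepsilon_1;x\mid g).
\end{equation}

We claim that the left side is $o(q)$. Put $\sigma=\beta(u_t,g)$, $\sigma'=\beta(u_{t_q},g_q)$ and $g'=u_tg\sigma^{-1}$. The pair $(g',\sigma x)$ has law $m$, and
\[
\gamma_q=(\sigma')^{-1}\beta(a^q,g')\,\sigma .
\]
The elements $\sigma$ and $\sigma'$ have the same law and integrable length. Hence $\EE|\gamma_q|<\infty$. By \eqref{zero}, the integer $\ell=\lceil\log^+\|D_x\gamma_q\|\rceil$ satisfies $\EE\ell=o(q)$.

Fix $q$. Let $c(x)$ be the dyadic cube of side $\rho$ containing $x$. The equality of laws above gives $H(c(x)\mid g)=H(c(x_q)\mid g,\varepsilon^q)$. Since $\gamma_q$ is a function of $(g,\varepsilon^q)$,
\begin{align*}
I(\varepsilon^q;c(x)\mid g)&=H(c(x_q)\mid g,\varepsilon^q)-H(c(x)\mid g,\varepsilon^q)\\
&\leq H(c(x_q)\mid c(x),\gamma_q).
\end{align*}
Choose a finite set $F\subset\Gamma$, and a set $E$ from Lemma \ref{diff} for the law of $x$, so large that the event $\mathcal B=\{\gamma_q\notin F\text{ or }x\notin E\}$ satisfies $\EE(|\gamma_q|1_{\mathcal B})\leq1$. Suppose that $\rho$ is small and that $c(x)$, $\gamma_q$ and $\ell$ are given. Outside $\mathcal B$, Lemma \ref{diff} leaves at most $C_re^{r\ell}$ possibilities for $c(x_q)$, where $C_r$ depends only on $r$. On $\mathcal B$ there are at most $L^{|\gamma_q|}$ possibilities. Any nonnegative integer variable satisfies $H(\ell)\leq\EE\ell+1$, and the indicator of $\mathcal B$ has entropy at most $\log2$. Thus
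\[
H(c(x_q)\mid c(x),\gamma_q)\leq(r+1)\EE\ell+1+\log(2C_rL).
\]
As $\rho\to0$, the quantity $I(\varepsilon^q;c(x)\mid g)$ increases to $I(\varepsilon^q;x\mid g)$. This proves the claim.

By \eqref{linear}, $I(\varepsilon_1;x\mid g)=0$. Writing $\nu^T_g=\frac1T\int_0^T\nu_{u_tg}\,dt$, this means that $\nu_g^{1/2}=\nu_g^{1}$ for almost every $g\in\mathcal F$, and hence for almost every $g\in G$. As $\nu^T_{ag}=\nu_g^{T/2}$, the family $\nu^{2^j}$ does not depend on $j\in\Z$. Letting $j\to-\infty$ shows that it equals $\nu$. Letting $j\to+\infty$ shows that it is invariant under $u_t$.
\end{proof}

We next describe the ergodic invariant measures.

\begin{theorem}\label{compact}
Suppose that $\Gamma$ has property (T). Let $\mu$ be an ergodic invariant probability measure on $M'$, and suppose that $D$ preserves a measurable inner product on the spaces $V_x$. Then $(M,\mu)$ is measurably isomorphic to $K/J$, where $K$ is a compact Lie group in which $\Gamma$ has dense image, $J$ is a closed subgroup, and $\dim K/J\leq r$.
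\end{theorem}

\begin{proof}
Extend the invariant inner product to $\R^r$, keeping $V_x^\perp$ orthogonal to $V_x$ and Euclidean. Write $|\cdot|_x$ for the norm. We apply Lemma \ref{diff} with $|\cdot|_x$ and $|\cdot|_{sx}$, $s\in S$, continuous on $E$. For $x,y\in E$ it gives
\begin{equation}\label{isom}
|sy-sx|_{sx}=(1+o(1))\,|y-x|_x\qquad\text{as }|y-x|\to0.
\end{equation}

\smallskip\noindent\emph{Step 1. The action has discrete spectrum.}
Put $B_x(\rho)=\{y\in M:|y-x|_x<\rho\}$ and $b_x(\rho)=\mu(B_x(\rho))$. Consider the unit vectors
\[
\psi_\rho(x,y)=b_x(\rho)^{-1/2}\,1_{B_x(\rho)}(y)\in L^2(\mu\times\mu).
\]
We show that they are almost invariant along a sequence $\rho\to0$.

Fix a small $\tau>0$ and take $\mu(E)>1-\tau$. For almost every $x$, the nondecreasing function $\Phi(t)=-\log b_x(e^{-t})$ is at most $(r+o(1))t$, because a measure on $\R^r$ has upper local dimension at most $r$ almost everywhere. Since
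\[
\int_0^T\big(\Phi(t+\tau)-\Phi(t-\tau)\big)\,dt\leq2\tau\,\Phi(T+\tau),
\]
the set of $t$ at which the integrand exceeds $\sqrt\tau$ has upper density at most $2r\sqrt\tau$. By Fubini's theorem and Fatou's lemma, there are arbitrarily small $\rho$ such that
\begin{equation}\label{annulus}
b_x(e^{-\tau}\rho)\geq e^{-\sqrt\tau}\,b_x(\rho)
\end{equation}
outside a set of $x$ of measure at most $3r\sqrt\tau$.

Apply the Besicovitch density theorem to a countable dense family of Euclidean norms. For almost every $x\in E$, the balls of one of these norms lie between $B_x(e^{-\tau}\rho)$ and $B_x(\rho)$. Hence
\[
\mu(B_x(e^{-\tau}\rho)\setminus E)=o(b_x(\rho)).
\]
By \eqref{isom}, $s$ maps $B_x(e^{-\tau}\rho)\cap E$ into $B_{sx}(\rho)$ when $x\in E$ and $\rho$ is small. Together with \eqref{annulus}, this gives
\[
\mu\big(B_x(\rho)\cap s^{-1}B_{sx}(\rho)\big)\geq(1-2\sqrt\tau)\,b_x(\rho)
\]
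outside a set of measure $O(\sqrt\tau)$. Apply the same estimate to $s^{-1}$ at $sx$. As $\mu$ is invariant, it bounds the same left side from below by $(1-2\sqrt\tau)\,b_{sx}(\rho)$. Therefore $\langle s\psi_\rho,\psi_\rho\rangle\geq1-O(\sqrt\tau)$, as required.

By property (T), along a sequence $\rho\to0$ there are invariant vectors $\psi'_\rho$ with $\|\psi_\rho-\psi'_\rho\|_2\to0$. Let $\mathcal K$ be the $\sigma$-algebra generated by the finite-dimensional subrepresentations of $L^2(\mu)$. An invariant kernel is a Hilbert--Schmidt intertwiner, so it is $\mathcal K\otimes\mathcal K$-measurable. For a continuous function $h$ on $M$, the functions $\int h(y)\psi_\rho(x,y)^2d\mu(y)$ tend to $h$ in $L^1$. So do the $\mathcal K$-measurable functions obtained by replacing $\psi_\rho$ with $\psi'_\rho$. Thus $\mathcal K$ is the full $\sigma$-algebra.

By Mackey's theorem \cite{mac}, $(M,\mu)\cong K/J$, where $K$ is a compact metrizable group acting faithfully on $K/J$, and $\Gamma$ has dense image in $K$. Let $\varphi:K\to M$ be the resulting equivariant map.

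\smallskip\noindent\emph{Step 2. Small displacements are almost parallel.}
For $k\in K\setminus J$, put
\[
w_k(g)=\varphi(gk)-\varphi(g)\in\R^r\qquad(g\in K).
\]
This is nonzero almost everywhere, and it tends to $0$ in measure as $k\to1$. From now on, $o(1)$ denotes a function on $K$ which tends to $0$ in measure as $k\to1$ in $K\setminus J$. Norms and projections at $g$ are $|\cdot|_{\varphi(g)}$ and $P_{\varphi(g)}$. Convergence in measure is the same for these norms as for the Euclidean one. Both $\varphi(g)$ and $\varphi(gk)$ have law $\mu$, so Lemma \ref{diff} gives, for $s\in S$,
\begin{equation}\label{equiv}
\begin{aligned}
w_k(g)&=Pw_k(g)+o(1)|w_k(g)|,\\
w_k(sg)&=D_{\varphi(g)}s\,Pw_k(g)+o(1)|w_k(g)|.
\end{aligned}
\end{equation}

Let $\mathcal H$ be the real Hilbert space of square-integrable sections $\xi(g)\in V_{\varphi(g)}$. The group $\Gamma$ acts on it isometrically through $D$. It acts ergodically on $K$, so the pointwise inner product of two invariant sections is constant. In particular, $\dim\mathcal H^\Gamma\leq r$. For $\delta\geq0$, put
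\[
\xi_{k,\delta}=\frac{Pw_k}{\delta+|w_k|}\in\mathcal H,
\]
and let $\bar\xi_{k,\delta}$ be its projection to $\mathcal H^\Gamma$. These sections are bounded by $1$. By \eqref{equiv}, $\|s\xi_{k,\delta}-\xi_{k,\delta}\|\to0$ as $k\to1$, uniformly in $\delta$. Property (T) gives $\|\xi_{k,\delta}-\bar\xi_{k,\delta}\|\to0$, uniformly in $\delta$.

Let $\delta_k>0$ be a median of $|w_k|$. The function $|w_k|/(\delta_k+|w_k|)$ has median $1/2$, and it differs by $o(1)$ from the constant $|\bar\xi_{k,\delta_k}|$. This constant therefore tends to $1/2$, and $|w_k|/\delta_k=1+o(1)$. With $\zeta_k=2\bar\xi_{k,\delta_k}$ we obtain
\begin{equation}\label{parallel}
w_k=\delta_k(\zeta_k+o(1)),\qquad \zeta_k\in\mathcal H^\Gamma,\qquad|\zeta_k|\to1.
\end{equation}
The $\zeta_k$ are bounded in a fixed finite-dimensional space of measurable maps $K\to\R^r$. Right translation is continuous in measure, so $\zeta_k(gk^{\pm1})=\zeta_k(g)+o(1)$. Now $w_{k^2}(g)=w_k(g)+w_k(gk)$ and $w_{k^{-1}}(g)=-w_k(gk^{-1})$. Hence
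\begin{equation}\label{double}
w_{k^2}=\delta_k(2\zeta_k+o(1)),\qquad w_{k^{-1}}=\delta_k(-\zeta_k+o(1)).
\end{equation}

\smallskip\noindent\emph{Step 3. The group $K$ is a Lie group and $\dim K/J\leq r$.}
By \eqref{double}, there is a neighbourhood $U$ of $1$ such that every $k\in U\setminus J$ satisfies
\[
\delta_k\leq1,\qquad k^2\notin J,\qquad\delta_{k^2}\geq\tfrac32\delta_k.
\]
Repeated squaring shows that every subgroup contained in $U$ lies in $J$. By the Peter--Weyl theorem, $U$ contains a closed normal subgroup $N$ with $K/N$ a Lie group. Since $N\subset J$ and the action on $K/J$ is faithful, $N$ is trivial.

The map $\Theta(k)=\bar\xi_{k,0}$ is continuous from $K\setminus J$ to $\mathcal H^\Gamma$. By \eqref{parallel} and \eqref{double}, $\Theta(k)-\Theta(k^{-1})-2\zeta_k\to0$ as $k\to1$. Take a small sphere around $0$ in a complement to the Lie algebra of $J$. On this sphere,
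\[
Y\longmapsto\Theta(\exp Y)-\Theta(\exp(-Y))
\]
is continuous, odd and nowhere zero. The Borsuk--Ulam theorem gives $\dim K/J\leq\dim\mathcal H^\Gamma\leq r$.
\end{proof}

\begin{corollary}\label{atomic}
Let $\Gamma$ be a lattice in $G$ and $r<\min\{n(G),d(G)\}$. Then every ergodic invariant probability measure on $M'$ is carried by a finite orbit.
\end{corollary}

\begin{proof}
Lemma \ref{facts}(iii) provides the invariant inner product. By Theorem \ref{compact} and Lemma \ref{facts}(iv), the space $K/J$ is finite.
\end{proof}

It remains to pass from a finite orbit to a finite image. In the next two statements, $\Lambda$ is a finitely generated group with $\mathrm{Hom}(\Lambda,\R)=0$, and measure and density refer to Lebesgue measure in charts. If a conical action of $\Lambda$ fixes $x$, then $\gamma\mapsto T_x\gamma$ is an action on $\R^r$. It induces a conical action on the \emph{tangent sphere} $S^{r-1}$ at $x$.

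\begin{lemma}\label{density}
Suppose that a conical action of $\Lambda$ fixes $x$ and is trivial on the tangent sphere at $x$. Then $\Fix(\Lambda)$ has density one at $x$.
\end{lemma}

\begin{proof}
For $v\neq0$ we have $T_x\gamma(v)=c_\gamma(v)v$, and $\gamma\mapsto\log c_\gamma(v)$ is a homomorphism to $\R$. So every $T_x\gamma$ is the identity.

Suppose that the conclusion fails. Then there are $t_i\to0$ such that, after rescaling at $x$ by $t_i$, the nonfixed points in the unit ball have measure at least $c>0$. For $s$ in a finite symmetric generating set, let $s_i$ be the rescaled map. By (C1), the function
\[
h_i=1_{B(0,2)}\sum_s\|Ds_i-\mathrm{Id}\|
\]
tends to $0$ in $L^1$. By the Hardy--Littlewood maximal inequality, there are nonfixed points $y_i\in B(0,1)$ at which the maximal function of $h_i$ tends to $0$. Put $\delta_i=\max_s|s_i(y_i)-y_i|$. These numbers are positive and tend to $0$. The maps
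\[
\hat s_i(v)=\frac{s_i(y_i+\delta_iv)-y_i}{\delta_i}
\]
are uniformly Lipschitz and satisfy $\max_s|\hat s_i(0)|=1$. By the choice of $y_i$, their differentials tend to $\mathrm{Id}$ in $L^1_{\mathrm{loc}}$. Along a subsequence they converge locally uniformly to translations, which are not all trivial. Each relation of $\Lambda$ holds for the $\hat s_i$ on any fixed ball when $i$ is large, so it holds in the limit. This gives a nonzero homomorphism $\Lambda\to\R^r$, a contradiction.
\end{proof}

\begin{theorem}\label{continuation}
A conical action of $\Lambda$ on a connected manifold is trivial if its fixed point set has positive measure.
\end{theorem}

\begin{proof}
We use induction on the dimension $r\geq1$. Suppose that the closed set $F=\Fix(\Lambda)$ has positive measure and is not the whole manifold. By connectedness, there is a ball in a chart in which both $F$ and its complement have positive measure. Slide a very small ball from a density point of $F$ to a point of the complement. At some position, $F$ fills exactly half of it. Repeating this inside the new ball gives nested balls, each half filled by $F$, which shrink to a point $x$. Both $F$ and its complement have positive upper density at $x$. In particular $x\in F$.

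Choose $t_i\to0$ such that the sets $F_i=(F-x)/t_i$ have measure at least $c>0$ in the unit ball. The points lying in infinitely many $F_i$ form a set of positive measure, and they are fixed by every $T_x\gamma$. So the action on the tangent sphere fixes a set of positive measure. That action is trivial: by induction if $r\geq2$, and because the sphere has two points if $r=1$. By Lemma \ref{density}, $F$ has density one at $x$. This contradicts the choice of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
(i) Here $M'=M$. Theorem \ref{measure} gives an invariant measure on the closed set. Apply Corollary \ref{atomic} to one of its ergodic components.

(ii) By Rademacher's theorem, $M'$ has full Lebesgue measure. So almost every ergodic component of the given measure is carried by $M'$. By Corollary \ref{atomic}, almost every orbit is finite. As $\Gamma$ has only countably many subgroups of finite index, one of them fixes a set of positive Lebesgue measure. If the action is conical, this subgroup acts trivially by Theorem \ref{continuation}.
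\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{examples}, it suffices to treat conical actions. We use induction on $r$, for all lattices in $G$ at once. The case $r=0$ is clear. Let $r\geq1$. Passing to a subgroup of finite index and treating the components separately, we may assume that $M$ is connected.

By Theorem \ref{lip}(i), a subgroup of finite index fixes a point $x$. This subgroup acts conically on the tangent sphere at $x$, which has dimension $r-1$. By induction, the kernel $\Lambda$ of the action on the sphere has finite index in $\Gamma$. It is a lattice, so it is finitely generated and $\mathrm{Hom}(\Lambda,\R)=0$. By Lemma \ref{density}, $\Fix(\Lambda)$ has positive measure. By Theorem \ref{continuation}, $\Lambda$ acts trivially on $M$. Hence the image of $\Gamma$ is finite.
\end{proof}

\begin{remark}
A conical action on a closed connected manifold of dimension $r=\rank G$ also has finite image if it preserves some probability measure, possibly singular. Indeed, Corollary \ref{atomic} gives a finite orbit, Theorem \ref{main} applies to the tangent sphere, and the proof ends as above. Thus a conical action of $\SL_n(\Z)$ with infinite image on a closed connected $(n-1)$-manifold has no invariant probability measure.
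\end{remark}

\begin{thebibliography}{99}

\bibitem{am} G. Alberti and A. Marchese, \textit{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. \textbf{26} (2016), 1--66.

\bibitem{av} A. Avila and M. Viana, \textit{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. \textbf{181} (2010), 115--178.

\bibitem{bhv} B. Bekka, P. de la Harpe and A. Valette, \textit{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{bv} M. Bridson and K. Vogtmann, \textit{Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. \textbf{86} (2011), 73--90.

\bibitem{bdz} A. Brown, D. Damjanovi\'c and Z. Zhang, \textit{$C^1$ actions on manifolds by lattices in Lie groups}, arXiv:1801.04009.

\bibitem{bfh1} A. Brown, D. Fisher and S. Hurtado, \textit{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. \textbf{196} (2022), 891--940.

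\bibitem{bfh2} A. Brown, D. Fisher and S. Hurtado, \textit{Zimmer's conjecture for actions of $\SL(m,\Z)$}, Invent. Math. \textbf{221} (2020), 1001--1060.

\bibitem{bfh3} A. Brown, D. Fisher and S. Hurtado, \textit{Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles}, arXiv:2105.14541.

\bibitem{brw} A. Brown, F. Rodriguez Hertz and Z. Wang, \textit{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, arXiv:1609.05565.

\bibitem{brw2} A. Brown, F. Rodriguez Hertz and Z. Wang, \textit{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. \textbf{19} (2023).

\bibitem{dh} B. Deroin and S. Hurtado, \textit{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem{vdd} L. van den Dries, \textit{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

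\bibitem{fm} D. Fisher and G. Margulis, \textit{Local rigidity for cocycles}, Surveys in Differential Geometry VIII, International Press, 2003, 191--234.

\bibitem{fs} D. Fisher and L. Silberman, \textit{Groups not acting on manifolds}, Int. Math. Res. Not. (2008).

\bibitem{ha} P. Hartman, \textit{On functions representable as a difference of convex functions}, Pacific J. Math. \textbf{9} (1959), 707--713.

\bibitem{le} F. Ledrappier, \textit{Positivity of the exponent for stationary sequences of matrices}, Lecture Notes in Math. \textbf{1186}, Springer, 1986, 56--73.

\bibitem{lmr} A. Lubotzky, S. Mozes and M. S. Raghunathan, \textit{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES \textbf{91} (2000), 5--53.

\bibitem{mac} G. Mackey, \textit{Ergodic transformation groups with a pure point spectrum}, Illinois J. Math. \textbf{8} (1964), 593--600.

\bibitem{ma} G. Margulis, \textit{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

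\bibitem{mz} D. Montgomery and L. Zippin, \textit{Topological Transformation Groups}, Interscience, 1955.

\bibitem{sh} Y. Shalom, \textit{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

\bibitem{th} W. Thurston, \textit{A generalization of the Reeb stability theorem}, Topology \textbf{13} (1974), 347--352.

\bibitem{we} S. Weinberger, \textit{$\SL(n,\Z)$ cannot act on small tori}, Geometric Topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 406--408.

\bibitem{wi} D. Witte, \textit{Arithmetic groups of higher $\mathbb{Q}$-rank cannot act on $1$-manifolds}, Proc. Amer. Math. Soc. \textbf{122} (1994), 333--340.

\bibitem{yepl} S. Ye, \textit{Piecewise linear actions and Zimmer's program}, arXiv:1301.6366.

\bibitem{ye} S. Ye, \textit{Euler characteristics and actions of automorphism groups of free groups}, Algebr. Geom. Topol. \textbf{18} (2018), 1195--1204.

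\bibitem{zi} R. Zimmer, \textit{Ergodic Theory and Semisimple Groups}, Birkh\"auser, 1984.

\bibitem{zi91} R. Zimmer, \textit{Spectrum, entropy, and geometric data for smooth actions of Kazhdan groups}, Israel J. Math. \textbf{75} (1991), 65--80.

\end{thebibliography}

\end{document}
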